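\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Remark D}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{thmF}{Corollary F}
\newtheorem*{thmG}{Remark G}
\newtheorem{thm}{Theorem}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Ric}{Ric}

\title[Index estimates for the fundamental group]{Index estimates for the fundamental group of minimal hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in a closed Riemannian manifold of any dimension, the number of generators of the fundamental group of a minimal hypersurface of bounded area grows at most linearly with its Morse index. The hypersurface may have a singular set of codimension seven. In that case the estimate concerns the regular part, whose fundamental group is therefore finitely generated. We deduce index estimates for the first Betti number over every field. In ambient dimension eight, where curvature estimates for stable hypersurfaces fail, we obtain a linear bound for the sum of all Betti numbers. The same results hold for complete hypersurfaces of Euclidean space with Euclidean volume growth, and give universal bounds for area-minimizing boundaries.
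\end{abstract}

\maketitle

\section{Introduction}

Let $(N^{n+1},g)$ be a closed Riemannian manifold and let $M^n\subset N^{n+1}$ be a minimal hypersurface. Variational constructions of such objects come with bounds on the area and on the Morse index, but usually give no direct information on the topology. This article is about how much of the topology can be recovered from those two bounds. We are mainly interested in the range $n\geq 7$, where the hypersurfaces produced by minimization or by min-max can be singular.

Two methods are available for comparing index and topology. The first turns harmonic one-forms into test functions for the second variation. It goes back to Ros \cite{Ros} and was developed by Savo \cite{Sav} and by Ambrozio, Carlotto and Sharp, for closed hypersurfaces \cite{ACS1} and for hypersurfaces with free boundary \cite{ACS2} (see \cite{Li,CG} for complete hypersurfaces in $\R^{n+1}$). It works in every dimension and needs no area bound. However, it requires a smooth hypersurface and a special ambient geometry, and it only detects real homology. These works are motivated by a conjecture of Marques, Neves and Schoen \cite{Nev}, according to which the index bounds the first real Betti number linearly when $N$ has positive Ricci curvature. The case of orientable two-sided surfaces was recently proved by Caniato \cite{Can}.

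The second method rests on curvature estimates for stable hypersurfaces. Following the finiteness theorem of Chodosh, Ketover and Maximo \cite{CKM}, Song \cite{Son} proved that under an area bound all Betti numbers are at most linear in the index, for any ambient metric (see \cite{CF} for the free boundary case). This requires $n\leq 6$. For $n=7$, Edelen \cite{Ede} showed that bounds on area and index leave finitely many diffeomorphism types, without a rate in terms of the index. For $n\geq 8$ we are not aware of any topological estimate that allows for singularities, or of any estimate for the fundamental group in a general metric.

In the statements below, a \emph{minimal hypersurface} $M$ is the regular part of a stationary, multiplicity one hypersurface whose singular set $\overline{M}\setminus M$ has zero $(n-2)$-dimensional measure (see Section \ref{sec:index}). This class contains all smooth, closed, embedded minimal hypersurfaces, whether one-sided or two-sided. Our main result holds without any restriction on the dimension.

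\begin{thmA}
Let $(N^{n+1},g)$ be a closed Riemannian manifold, $n\geq 2$, and let $a>0$. There exists a constant $C=C(N,g,a)$ with the following property. If $M^n\subset N$ is a minimal hypersurface of finite index and of area at most $a$, then the fundamental group of each component of $M$ is generated by at most
\[
C\,(1+\ind(M))
\]
elements.
\end{thmA}

The number of components of $M$ is bounded in terms of the area. We therefore obtain an estimate for the first homology group which includes its torsion.

\begin{thmB}
Under the assumptions of Theorem A, the group $H_1(M;\mathbb{Z})$ is generated by at most $C(1+\ind(M))$ elements. In particular, for every field $\F$,
\[
\dim H_1(M;\F)\leq C\,(1+\ind(M)).
\]
\end{thmB}

In the first dimension in which singularities occur we can control the whole homology. Song \cite{Son} expected his estimate to fail from ambient dimension eight on. It does in fact hold in that dimension.

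\begin{thmC}
Let $(N^{8},g)$ be a closed Riemannian manifold and let $a>0$. There exists a constant $C=C(N,g,a)$ such that every minimal hypersurface $M^7\subset N$ of area at most $a$ satisfies, for every field $\F$,
\[
\sum_{k=0}^{7}\dim H_k(M;\F)\leq C\,(1+\ind(M)).
\]
\end{thmC}

\begin{thmD}
Even for stable hypersurfaces, finite generation in Theorem A is not evident. Simon \cite{Sim2} has shown that, for suitable smooth metrics, the singular set of a stable minimal hypersurface can be any closed subset of an affine subspace, for instance a Cantor set. Concerning the rate, a sublinear bound is already false for $n=2$: the Lawson surfaces $\xi_{g,1}$, $g\geq2$, have area less than $8\pi$ and index $2g+3$ (see \cite{KW}).
\end{thmD}

Our proofs also apply to complete hypersurfaces of Euclidean space. When $n\geq3$, a smooth two-sided one of finite index has finitely many ends, by Li and Wang \cite{LW}. For $n\leq 6$, finite index and Euclidean volume growth imply finite total curvature (see \cite{Tys}). The latter implication fails for $n\geq 7$, but the following remains true.

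\begin{thmE}
Let $M^n\subset\R^{n+1}$, $n\geq2$, be a minimal hypersurface of finite index whose area in $B_R(0)$ is at most $\Lambda R^n$ for all $R>0$. Then the fundamental group of each component of $M$ is generated by at most $C(n,\Lambda)(1+\ind(M))$ elements. If $n=7$, the same bound holds for the sum of the Betti numbers of $M$ over any field.
\end{thmE}

\begin{thmF}
For every $n$ there exists $C(n)$ such that the fundamental group of the regular part of any area-minimizing boundary in $\R^{n+1}$ is generated by at most $C(n)$ elements. The same holds for the regular part of the link of any area-minimizing hypercone.
\end{thmF}

\begin{thmG}
Our constants depend on the area bound and are obtained by compactness. The results therefore do not settle the area-free conjecture recalled above. We make no claim about the higher Betti numbers when $n\geq 8$, nor about hypersurfaces with free boundary.
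\end{thmG}

The main new ingredient is Proposition \ref{prop:lef}, a local statement of Lefschetz type: in a stable ball, every loop can be deformed into the region where the curvature is bounded. It takes the place of the curvature estimates, and it is proved by a De Giorgi iteration on a covering space of $M$. The combination of stability with the Bochner formula is due to Schoen and Yau \cite{SY}. Our proposition can be seen as a local version, for coverings, of the one-end theorem of Cao, Shen and Zhu \cite{CSZ}, and it is related to the connectedness theorem of Bombieri and Giusti \cite{BG}. The idea of counting unstable balls after removing almost conical regions is Song's \cite{Son}. We implement it through a decomposition of finite point sets in the spirit of \cite{CK}.

Section \ref{sec:index} collects what we need on stable hypersurfaces and on the index. The Lefschetz property is established in Section \ref{sec:bochner}, and the decomposition of the ambient manifold in Section \ref{sec:dec}. Theorem A, Corollary B and Theorem C are proved in Section \ref{sec:proof}, and the Euclidean statements in Section \ref{sec:eucl}.

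\section{The index of minimal hypersurfaces with singularities}\label{sec:index}

From now on $N^{n+1}$ is either a closed Riemannian manifold or $\R^{n+1}$, and $n\geq 2$. We write $d$ for the distance of $N$, $d_p=d(p,\cdot)$, and $B_r(p)$ for open geodesic balls. The $n$-dimensional measure of a set $E$ is denoted by $|E|$.

A \emph{minimal hypersurface} is a smooth embedded hypersurface $M\subset N$, without boundary and of locally finite area, such that:
\begin{itemize}
\item $M$ is stationary in $N$ as a multiplicity one varifold;
\item the closed set $\sing M=\overline M\setminus M$ satisfies $\mathcal H^{n-2}(\sing M)=0$;
\item $M$ contains every point near which $\overline M$ is a smooth embedded hypersurface.
\end{itemize}
The index of $M$ is the supremum of the dimensions of the spaces of compactly supported normal fields on which the second variation of area is negative definite. We say that $M$ is \emph{stable in} an open set $U$ if $M\cap U$ has index zero. Clearly $M$ cannot be unstable in more than $\ind(M)$ pairwise disjoint open sets.

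If $N$ is closed, we embed it isometrically in a Euclidean space. We then fix $r_1>0$ so small that every ball of radius at most $r_1$, rescaled to unit size, is $C^3$-close to a Euclidean ball and has second fundamental form of norm at most one. We also require that, for a suitable $\kappa\geq0$, the ratio
\[
\Theta(p,r)=e^{\kappa r}r^{-n}|M\cap B_r(p)|
\]
is non-decreasing in $r\in(0,r_1]$ for all $p$ and all stationary $M$. If $N=\R^{n+1}$ we set $r_1=\infty$ and $\kappa=0$. \emph{We assume throughout that $M$ has finite index and that}
\begin{equation}\label{eq:density}
\Theta(p,r)\leq\Lambda\qquad\text{for all } p\in N \text{ and } r\leq r_1 .
\end{equation}
In the closed case this follows from an area bound. Unless stated otherwise, constants depend only on $N$ and $\Lambda$, and $C$ may change from line to line.

If $B$ is a ball of radius at most $r_1$, then $B\setminus\sing M$ is simply connected, so $M\cap B$ is two-sided. We shall use the regularity and compactness theory of Schoen and Simon in the following form.

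\begin{thm}[{\cite{SS}}]\label{thm:ss}
Let $g_j$ be metrics on an open ball of $\R^{n+1}$ that converge smoothly to a metric. Let $M_j$ be stable minimal hypersurfaces for $g_j$ with uniformly bounded area. Then a subsequence converges to a stationary integral varifold whose support is a smooth embedded hypersurface outside a relatively closed set $\Sigma$. This set is empty if $n\leq6$, discrete if $n=7$, and of Hausdorff dimension at most $n-7$ in general. Away from $\Sigma$ the convergence is locally smooth and graphical, possibly with multiplicity.
\end{thm}

In particular, the same description applies to $\sing M$ in any open set where $M$ is stable.

The \emph{regularity scale} of $M$ at $x\in N$ is
\[
\varrho(x)=\sup\{s\leq r_1:\ B_s(x)\cap\sing M=\emptyset,\ |A|\leq s^{-1}\text{ on }M\cap B_s(x)\},
\]
where $A$ is the second fundamental form and $\varrho=0$ on $\sing M$. It is $1$-Lipschitz, or identically infinite in the trivial case of parallel hyperplanes. There is $c_1=c_1(n)\in(0,1/10)$ such that, for $x\in M$ and $t\leq c_1\varrho(x)$, the intrinsic ball of $M$ with centre $x$ and radius $t$ is relatively compact, strongly convex, and of area at least $c_1t^n$.

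Let $S$ be a compact set with $\mathcal H^{n-2}(S)=0$. Cover it by finitely many balls $B_{t_i}(y_i)$, $y_i\in S$, with $\sum t_i^{n-2}$ as small as we wish, and put
\begin{equation}\label{eq:eta}
\eta=\min_i\ \min\{1,\ t_i^{-1}(d_{y_i}-t_i)_+\}.
\end{equation}
Then $\eta$ vanishes on these balls, and \eqref{eq:density} gives
\begin{equation}\label{eq:etaest}
\int_M|\nabla\eta|^2+|M\cap\{\eta<1\}|\leq C\sum_i t_i^{n-2}.
\end{equation}
Multiplying vector fields by such functions, we see that every component of $M\cap B_r(x)$ is itself stationary in $B_r(x)$. By monotonicity, there is $c_2>0$ such that
\begin{equation}\label{eq:lower}
\text{the component of }M\cap B_r(x)\text{ through }x\in M\text{ has area at least }c_2r^n
\end{equation}
for all $r\leq r_1$.

The next lemma says that, in a stable ball, the region of large curvature has small capacity.

\begin{lemm}\label{lem:cap}
For every $\epsilon>0$ there exists $\delta>0$ with the following property. If $M$ is stable in $B_{4r}(p)$ and $4r\leq r_1$, then there is a Lipschitz function $\chi:B_{2r}(p)\to[0,1]$ which vanishes on $\{\varrho\leq\delta r\}$ and satisfies
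\[
r^{2-n}\int_{M\cap B_{2r}(p)}|\nabla\chi|^2+r^{-n}|M\cap B_{2r}(p)\cap\{\chi<1\}|\leq\epsilon .
\]
\end{lemm}

\begin{proof}
Suppose that the statement fails with $\delta=1/j$ for $M_j$, $p_j$, $r_j$. Rescale so that $r_j=1$, use normal coordinates at $p_j$, and pass to a subsequence to which Theorem \ref{thm:ss} applies in $B_4$. Let $\eta$ be the function \eqref{eq:eta} for $S=\Sigma\cap\overline B_3$. By \eqref{eq:etaest}, it can be chosen to satisfy the required inequality on $M_j$ for all large $j$. The support of $\eta$ in $\overline B_{5/2}$ is compact and disjoint from $\Sigma$. Hence the regularity scale of $M_j$ is bounded below on it by a positive number independent of $j$. So $\chi=\eta$ has all the required properties for large $j$, a contradiction.
\end{proof}

The index enters our arguments only through the following lemma. Let $r_0\leq 10^{-4}r_1$ be a positive number, to be chosen later; in the Euclidean case $r_0=\infty$. Given a finite non-empty set $D\subset N$, write
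\[
\tau(x)=d(x,D).
\]
We call $D$ \emph{admissible} if $\tau\leq r_0$ and $M$ is stable in $B_{\tau(x)/4}(x)$ for every $x\notin D$. A finite set that contains an admissible set is admissible.

\begin{lemm}\label{lem:adm}
There exists an admissible set with at most $\ind(M)+C$ points, where $C$ depends only on $N$ and $r_0$.
\end{lemm}

\begin{proof}
Let $\sigma(x)$ be the supremum of the radii $s\leq r_1$ such that $M$ is stable in $B_s(x)$. We claim that $\sigma>0$. Points have zero capacity in $M$, so a destabilizing field in $B_s(x)$ can be chosen to vanish near $x$. If $M$ were unstable in all balls centred at $x$, we would find infinitely many such fields with disjoint supports, which is impossible.

If $N=\R^{n+1}$ and $M$ is stable, we take $D=\{0\}$. In all other cases $\sigma$ is finite and $1$-Lipschitz. It is also proper in the Euclidean case, since $M$ is stable outside a compact set.

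Put $X_0=\{\sigma\leq r_1/4\}$. As long as $X_{j-1}\neq\emptyset$, choose a minimum point $p_j$ of $\sigma$ on $X_{j-1}$ and put
\[
X_j=\{x\in X_{j-1}:\ d(x,p_j)\geq4\sigma(x)\}.
\]
For $i<j$ we have $d(p_i,p_j)\geq4\sigma(p_j)\geq2\sigma(p_i)+2\sigma(p_j)$. Thus the balls $B_{2\sigma(p_j)}(p_j)$ are disjoint, and $M$ is unstable in each of them. The process therefore stops after at most $\ind(M)$ steps.

Every $x\in X_0$ is at distance less than $4\sigma(x)$ from some $p_j$, and $\sigma>r_1/4$ outside $X_0$. It suffices to let $D$ consist of the points $p_j$ and, in the closed case, of an $r_0$-dense subset of $N$.
\end{proof}

\section{The Bochner formula on covering spaces}\label{sec:bochner}

In this section we rescale a ball $B_{4r}(p)$, $4r\leq r_1$, so that $r=1$, and we write $B_s=B_s(p)$. We assume that $M$ is stable in $B_4$. Put $q=2n/(n-1)$. For $\varphi\in H^1$ with compact support in $M\cap B_2$, stability and the Michael--Simon inequality \cite{MS}, applied to $\varphi^2$, give
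\begin{equation}\label{eq:two}
\int|A|^2\varphi^2\leq\int\big(|\nabla\varphi|^2+C\varphi^2\big),\qquad
\|\varphi\|_{L^q}^2\leq C\int\big(|\nabla\varphi|^2+\varphi^2\big),
\end{equation}
with $C=C(n)$. Since $A$ is trace-free, the Gauss equation gives
\begin{equation}\label{eq:ric}
\Ric_M\geq-\tfrac{n-1}{n}|A|^2-C(n).
\end{equation}

Let $W$ be a component of $M\cap B_2$ and let $\pi:\widetilde W\to W$ be a connected covering, possibly of infinite degree. We give $\widetilde W$ the pulled-back metric and identify functions on $W$ with their lifts. For a function $\varphi$ on $\widetilde W$ we set
\[
\overline\varphi(x)=\Big(\sum_{y\in\pi^{-1}(x)}\varphi(y)^2\Big)^{1/2}.
\]
Then
\[
|\nabla\overline\varphi|^2\leq\sum_{y\in\pi^{-1}(\cdot)}|\nabla\varphi(y)|^2,\qquad \sum_{y\in\pi^{-1}(\cdot)}|\varphi(y)|^q\leq\overline\varphi^{\,q}.
\]
Applying \eqref{eq:two} to $\overline\varphi$, we conclude that \eqref{eq:two} also holds on $\widetilde W$, for every $\varphi\in H^1(\widetilde W)$ supported over a compact subset of $W$.

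\begin{lemm}\label{lem:bochner}
Let $U\subset W$ be open and let $u\in H^1(\pi^{-1}(U))$ satisfy $\Delta u\in L^2$. For every Lipschitz function $\psi$ with compact support in $U$,
\[
\big\|\psi|\nabla u|\big\|_{L^q}^2\leq C(n)\int\psi^2(\Delta u)^2+(\psi^2+|\nabla\psi|^2)|\nabla u|^2 .
\]
\end{lemm}

\begin{proof}
Interior estimates on evenly covered balls, summed over the sheets, show that $\nabla^2u$ is square integrable over compact subsets of $U$. The Bochner formula yields
\[
\int\psi^2\big(|\nabla^2u|^2+\Ric_M(\nabla u,\nabla u)-(\Delta u)^2\big)
=\int\Delta u\,\langle\nabla u,\nabla\psi^2\rangle-\nabla^2u(\nabla u,\nabla\psi^2).
\]
This identity is linear in $\psi^2$, so on an infinite covering it follows from a partition of unity and summation over the sheets.

The first inequality in \eqref{eq:two}, with $\varphi=\psi|\nabla u|$, gives
\[
\int|A|^2\psi^2|\nabla u|^2\leq\tfrac{n+1}{n}\int\psi^2|\nabla^2u|^2+C\int(\psi^2+|\nabla\psi|^2)|\nabla u|^2 .
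\]
We combine these two formulae with \eqref{eq:ric}. Since $\frac{n-1}{n}\cdot\frac{n+1}{n}<1$, all terms containing $\nabla^2u$ can be absorbed. Hence $\int\psi^2|\nabla^2u|^2$ is bounded by the right-hand side of the asserted inequality. The second inequality in \eqref{eq:two} concludes the proof.
\end{proof}

We now show that a function on $\widetilde W$ which passes from $0$ to $1$ with little energy is close to a locally constant function. In other words, coverings of stable hypersurfaces have no thin necks.

\begin{prop}\label{prop:dg}
There exists $\epsilon_0=\epsilon_0(n)\in(0,1)$ with the following property. Let $f:\widetilde W\to[0,1]$ be locally Lipschitz, with $\overline f$ bounded, and suppose that
\[
Y:=\int|\nabla f|^2+|\{0<f<1\}|\leq\epsilon_0 .
\]
Then there is a locally constant function $f_\infty$ on $\pi^{-1}(B_{3/2})$ that coincides with $f$ outside a set of measure at most $18\,Y$.
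\end{prop}

\begin{proof}
Put $\Omega_k=\pi^{-1}(B_{3/2+2^{-k-1}})$ and $f_0=f$. We shall construct locally Lipschitz functions $f_k:\Omega_k\to[0,1]$ with $\overline f_k$ bounded. Let $Y_k$ denote the quantity $Y$ computed for $f_k$ on $\Omega_k$.

Suppose that $f_k$ is given and that $Y_k\leq1$. Put $L=\sup\overline f_k$. As $W$ has finite area, $f_k\in H^1(\Omega_k)$. Let $u$ be the unique minimizer of
\[
\int_{\Omega_k}|\nabla u|^2+(u-f_k)^2
\]
in $H^1(\Omega_k)$, with no boundary condition. Then $\Delta u=u-f_k$, the function $u$ is of class $C^1$, and comparison with $f_k$ gives
\begin{equation}\label{eq:energy}
\int_{\Omega_k}|\nabla u|^2+(u-f_k)^2\leq\int_{\Omega_k}|\nabla f_k|^2 .
\end{equation}
By truncation, $0\leq u\leq1$.

We also have $\overline u\leq L$. Indeed, over an evenly covered ball, $u$ and $f_k$ are maps into $\ell^2$. Replacing $u$ by $u\min\{1,L/\overline u\}$ amounts to composing with the nearest point projection onto the ball of radius $L$ in $\ell^2$. This projection is $1$-Lipschitz and fixes $f_k$, so it does not increase the functional, and uniqueness applies.

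Let $\psi$ be a cut-off function on $N$ with compact support in $B_{3/2+2^{-k-1}}$, equal to one on $B_{3/2+2^{-k-2}}$, and with $|\nabla\psi|\leq C2^k$. Put $w=\min\{u,1-u\}$.\\

\noindent\textit{Claim:} $\ \|\psi|\nabla u|\|_{L^q}^2+\|\psi w\|_{L^q}^2\leq C(n)\,4^k\,Y_k$.\\

We have $|\nabla w|=|\nabla u|$ almost everywhere. Moreover $w\leq|u-f_k|+\min\{f_k,1-f_k\}$, so $\int w^2\leq2Y_k$. If the support of $\psi$ contains no singular point, the claim follows from \eqref{eq:energy}, Lemma \ref{lem:bochner} and \eqref{eq:two}.

Otherwise $n\geq7$, and $S=\sing M\cap\operatorname{supp}\psi$ satisfies $\mathcal H^{n-4}(S)=0$. Let $y\in S$ and let $t$ be small. Take a cut-off function $\zeta$ equal to one on $B_{2t}(y)$ and supported in $B_{3t}(y)$, and test the equation for $u$ with $\zeta^2u$. Using $\overline u\leq L$ and \eqref{eq:density}, we get
\[
\int_{\pi^{-1}(B_{2t}(y))}|\nabla u|^2\leq CL^2\,t^{n-2}.
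\]
Consequently, the function $\eta$ in \eqref{eq:eta} satisfies
\[
\int|\nabla\eta|^2\big(|\nabla u|^2+w^2\big)\leq CL^2\sum_it_i^{n-4},
\]
and the right-hand side can be made arbitrarily small. We apply the previous argument to $\psi\eta$ and let $\eta\to1$. The claim follows from Fatou's lemma, with a constant that depends neither on $L$ nor on $\Lambda$.\\

Now define, on $\Omega_{k+1}$,
\[
f_{k+1}=\min\{1,(3u-1)_+\}.
\]
Since $f_{k+1}\leq\frac32u$, the function $\overline f_{k+1}$ is bounded. Put
\[
Z=\{0<f_{k+1}<1\}=\Omega_{k+1}\cap\{\tfrac13<u<\tfrac23\}.
\]
Both $Z$ and $\{f_{k+1}\neq f_k\}$ are contained in $\{0<f_k<1\}\cup\{|u-f_k|>\frac13\}$. By \eqref{eq:energy},
\begin{equation}\label{eq:change}
|Z|\leq9Y_k,\qquad|\{f_{k+1}\neq f_k\}|\leq9Y_k .
\end{equation}
On $Z$ we have $w\geq\frac13$. The Claim and H\"older's inequality then give
\[
|Z|\leq C\,(4^kY_k)^{\frac{n}{n-1}},\qquad
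\int_{\Omega_{k+1}}|\nabla f_{k+1}|^2\leq9\,\big\|\psi|\nabla u|\big\|_{L^q}^2\,|Z|^{\frac1n}\leq C\,4^k\,Y_k^{1+\frac1n}.
\]
Hence
\[
Y_{k+1}\leq C_*\,16^k\,Y_k^{1+\frac1n},\qquad C_*=C_*(n).
\]

Choose $\epsilon_0$ so that $C_*\epsilon_0^{1/n}\leq16^{-n}$. By induction, $Y_k\leq16^{-nk}Y$ for all $k$. By \eqref{eq:change}, the sequence $f_k$ is eventually constant at almost every point of $\pi^{-1}(B_{3/2})$. Its limit $f_\infty$ differs from $f$ on a set of measure at most $9\sum_kY_k\leq18Y$. Since $\nabla f_k\to0$ in $L^2$, the weak gradient of $f_\infty$ vanishes, so $f_\infty$ has a locally constant representative.
\end{proof}

We can now prove the Lefschetz property. Here and below, homotopies of paths fix the endpoints and take place in $M$.

\begin{prop}\label{prop:lef}
Suppose that $M$ is stable in $B_{4r}(p)$, where $4r\leq r_1$.
\begin{enumerate}
\item There is $\delta_*\in(0,\frac12)$ such that, if $p\in M$, the component of $M\cap B_r(p)$ through $p$ contains a point where $\varrho>\delta_*r$.
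\item For every $\delta_0\in(0,\frac12)$ there is $\delta_1\in(0,\delta_0)$ with the following property. Every path in $M\cap B_r(p)$ whose endpoints satisfy $\varrho>\delta_0r$ is homotopic to a path in $M\cap B_{2r}(p)\cap\{\varrho>\delta_1r\}$.
\end{enumerate}
The constants $\delta_*$ and $\delta_1$ do not depend on $M$, $p$ or $r$.
\end{prop}

\begin{proof}
Rescale so that $r=1$. For part (1), apply Lemma \ref{lem:cap} with $\epsilon<c_2$. By \eqref{eq:lower}, the component contains a point where $\chi=1$.

For part (2), let $\gamma$ be a path from $x$ to $y$ as in the statement. Let $D_x$ and $D_y$ be the intrinsic balls of radius $c_1\delta_0$ about $x$ and $y$. They are simply connected, contained in $B_{3/2}\cap\{\varrho>\delta_0/2\}$, and of area at least $v_0=c_1^{n+1}\delta_0^n$. Fix $\epsilon\leq\epsilon_0$ with $19\epsilon<v_0$. Let $\delta$ and $\chi$ be given by Lemma \ref{lem:cap}, and put $\delta_1=\min\{\delta,\delta_0/2\}$.

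Let $W$ be the component of $M\cap B_2$ through $x$, and let $T$ be the component of $W\cap\{\varrho>\delta_1\}$ through $x$. Consider the covering $\pi:(\widetilde W,\tilde x)\to(W,x)$ that corresponds to the image of $\pi_1(T,x)$ in $\pi_1(W,x)$. The inclusion of $T$ lifts to $\widetilde W$. Its image $\widetilde T\ni\tilde x$ is a component of $\pi^{-1}(\{\varrho>\delta_1\})$, and $\pi$ maps it bijectively onto $T$.

Define $f=\chi$ on $\widetilde T$ and $f=0$ elsewhere. As $\chi$ vanishes on $\partial\widetilde T$, the function $f$ is locally Lipschitz. As $\widetilde T$ covers $T$ only once, we have $\overline f\leq1$ and $Y\leq\epsilon$, whatever the degree of $\pi$. Let $f_\infty$ be given by Proposition \ref{prop:dg}.

The lift of $D_x$ through $\tilde x$ lies in $\widetilde T$. On it, $f=1$ outside a set of measure $\epsilon$, and $f=f_\infty$ outside a set of measure $18\epsilon$. Hence $f_\infty(\tilde x)=1$.

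Lift $\gamma$ starting at $\tilde x$, and let $\tilde y$ be the endpoint. Since $f_\infty$ is locally constant, it equals $1$ at $\tilde y$, and so on the lift of $D_y$ through $\tilde y$. Therefore $f$ is non-zero somewhere on this lift, which must then meet $\widetilde T$. The lift is connected and $\varrho>\delta_1$ on it, so $\tilde y\in\widetilde T$.

Join $\tilde x$ to $\tilde y$ in $\widetilde T$, and let $\gamma'$ be the projection of this path. The loop formed by $\gamma$ and the reverse of $\gamma'$ has a closed lift. By the choice of the covering, it is homotopic to a loop in $T$. Thus $\gamma$ is homotopic to a path in $T$.
\end{proof}

\section{The decomposition obtained from the index}\label{sec:dec}

Let $D$ be an admissible set. We first transfer Proposition \ref{prop:lef} to the scale $\tau=d(\cdot,D)$.

\begin{lemm}\label{lem:thick}
There are $\delta_0>\delta>0$, independent of $D$ and $r_0$, such that:
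\begin{enumerate}
\item every $x\in M\setminus D$ can be joined in $M\cap B_{\tau(x)/100}(x)$ to a point where $\varrho>\delta_0\tau$;
\item every path $\gamma$ in $M\setminus D$ whose endpoints satisfy $\varrho>\delta_0\tau$ is homotopic to a path on which $\varrho>\delta\tau$ and which is contained in $\bigcup_{x\in\gamma}B_{\tau(x)/10}(x)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) follows from Proposition \ref{prop:lef}(1) with $r=\tau(x)/100$ and $\delta_0=\delta_*/101$.

For part (2), subdivide $\gamma$ at points $x_i$ so that the arc from $x_i$ to $x_{i+1}$ lies in $B_{\tau(x_i)/100}(x_i)$. Join each $x_i$ to a point $y_i$ as in part (1), taking $y_i=x_i$ at the two endpoints. The resulting path from $y_i$ to $y_{i+1}$ lies in $B_r(x_i)$, where $r=\tau(x_i)/25$. Its endpoints satisfy $\varrho>\delta_0r$, and $M$ is stable in $B_{4r}(x_i)$. We apply Proposition \ref{prop:lef}(2) to each of these paths and take $\delta=\delta_1/30$.
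\end{proof}

The number of balls of radius comparable to $\tau$ needed to cover $N\setminus D$ is infinite. The point of this section is that, apart from a number of them proportional to $\#D$, they lie in annuli where $M$ is almost conical. Fix $K=512$.

\begin{lemm}\label{lem:cone}
For every $\delta>0$ there are $\epsilon>0$ and $r_0>0$ (with $r_0=\infty$ if $N=\R^{n+1}$) such that the following holds. Let $p\in N$ and $r\leq r_0$. Suppose that $M$ is stable in $B_{d_p(x)/8}(x)$ whenever $2r/K<d_p(x)<Kr/2$, and that
\[
\Theta(p,Kr)-\Theta(p,r/K)\leq\epsilon .
\]
\begin{enumerate}
\item Let $x\in M$ satisfy $r/8\leq d_p(x)\leq32r$ and $\varrho(x)\geq\delta r$. Then the integral curve of $\nabla d_p/|\nabla d_p|^2$ through $x$, where the gradient is taken on $M$, is defined for all values of $d_p$ in $[r/32,128r]$. In particular $\nabla d_p\neq0$ along it.
\item If $n=7$, then $\varrho\geq c_0r$ on $\{\frac{9}{10}r\leq d_p\leq3r\}$. In this assertion $\epsilon$, $r_0$ and $c_0>0$ can be taken independent of $\delta$.
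\end{enumerate}
\end{lemm}

\begin{proof}
Consider a sequence of counterexamples with $\epsilon\to0$. In the closed case let also $r_0\to0$, and for part (2) let $c_0\to0$. After rescaling by $1/r$, a subsequence $M_j$ converges to a stationary varifold in $B_K\subset\R^{n+1}$ whose density ratio about the origin is constant between the radii $1/K$ and $K$. By the monotonicity formula, the limit is a cone in this annulus (see \cite[\S19]{Sim1}).

Theorem \ref{thm:ss} applies locally in $\{2/K<|y|<K/2\}$. The singular set $\Sigma$ of the limit in this region is a union of radial segments crossing it. If $n=7$ then $\Sigma$ is discrete, hence empty. The convergence is then smooth, and this contradicts the failure of part (2).

For part (1), let $x_j\to x$ be the points where the assertion fails. Since $\varrho(x_j)\geq\delta$, near $x$ the hypersurfaces $M_j$ consist of disjoint graphs of bounded curvature. By the maximum principle the limit is smooth near $x$, so the ray through $x$ does not meet $\Sigma$. Near the part of this ray where $1/64\leq|y|\leq200$, the sheets of $M_j$ converge smoothly to the cone. On the cone, the vector field in question is the unit radial field. Hence, for large $j$, its integral curve through $x_j$ follows the ray over the whole required range. This is a contradiction.
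\end{proof}

Order the points of $D$ as follows. The point $p_1$ is arbitrary, and $p_j$ is a point of $D$ at maximal distance $t_j$ from $\{p_1,\dots,p_{j-1}\}$. With $t_1=\infty$, the sequence $t_j$ is non-increasing. For $r>0$ put
\[
D_r=\{p_j:\ t_j\geq r\}.
\]
Distinct points of $D_r$ are at distance at least $r$, and every point of $D$ is at distance less than $r$ from $D_r$.

For $r\in2^{\mathbb Z}$ with $r\leq r_0$, and for $p\in D_r$, we define the \emph{cell}
\[
U(p,r)=\{x\in N:\ d_p(x)<3r,\ \tau(x)>\tfrac9{10}r\}.
\]
Cells are open. They cover $N\setminus D$, because a point with $r\leq\tau<2r$ is at distance less than $3r$ from $D_r$. On $U(p,r)$ we have $\frac9{10}r<\tau\leq d_p<3r$.

Given $\epsilon>0$, we say that the cell $U(p,r)$ is \emph{good} if
\begin{equation}\label{eq:good}
D\cap\{r/K\leq d_p\leq Kr\}=\emptyset\qquad\text{and}\qquad\Theta(p,Kr)-\Theta(p,r/K)\leq\epsilon,
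\end{equation}
and \emph{bad} otherwise. For a good cell,
\begin{equation}\label{eq:tau}
d_p/2\leq\tau\leq d_p\qquad\text{on }\{2r/K<d_p<Kr/2\},
\end{equation}
so the stability assumption of Lemma \ref{lem:cone} is satisfied. A good cell also contains the annulus $\{r\leq d_p<3r\}$.

A \emph{neck} is the union of the cells $U(p,r)$, for a fixed $p$, over a maximal set of consecutive dyadic radii for which they are good. We denote the infimum and supremum of these radii by $r_-\geq0$ and $r_+\leq\infty$.

\begin{lemm}\label{lem:count}
The number of bad cells and of necks is at most $C\,\#D$, where $C$ also depends on $\epsilon$. Distinct necks are disjoint. Each neck meets at most two bad cells, and each bad cell meets at most $C$ bad cells.
\end{lemm}

\begin{proof}
For fixed $p$, the function $\Theta(p,\cdot)$ is monotone and takes values in $[0,\Lambda]$. Hence the second condition in \eqref{eq:good} fails for at most $19\Lambda/\epsilon$ dyadic radii.

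Suppose that the first condition fails for $(p,r)$, so that $r/K\leq d(p,z)\leq Kr$ for some $z\in D$. Choose $z'\in D_{r/2K}$ with $d(z,z')<r/2K$. Then $z'\neq p$ and $d(p,z')\leq2Kr$. Let $p_j$ be whichever of $p$ and $z'$ comes later in the ordering. Then
\[
r/2K\leq t_j\leq2Kr,\qquad d(p,p_j)\leq2Kr .
\]
For a given $j$, the first condition leaves boundedly many dyadic radii $r$. For each of them the second leaves boundedly many $p\in D_r$, since $D_r$ is $r$-separated. Thus there are at most $C\,\#D$ bad cells. For each $p$, the number of necks centred at $p$ exceeds the number of bad cells centred at $p$ by at most one.

If $U(p,r)$ meets $U(p',r')$, then $r'/r\in\{\frac12,1,2\}$ and $d(p,p')<9r$. So each cell meets boundedly many others. If in addition $p'\neq p$, then $d(p,p')\geq\min\{r,r'\}\geq r/2$, and $U(p,r)$ is bad. Hence a good cell only meets cells with the same centre and an adjacent radius. The remaining assertions follow.
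\end{proof}

\section{Proof of the main results}\label{sec:proof}

We begin with Theorem A. The proof only uses \eqref{eq:density}, and is valid both for closed $N$ and for $N=\R^{n+1}$.

\begin{proof}[Proof of Theorem A]
Let $\delta_0$ and $\delta$ be as in Lemma \ref{lem:thick}. Choose $\epsilon$ and $r_0$ by Lemma \ref{lem:cone}, applied with $\delta/16$. Let $D$ be an admissible set with $\#D\leq\ind(M)+C$.

By a \emph{piece} we mean a bad cell or a neck. By Lemma \ref{lem:count} there are at most $C(1+\ind(M))$ pieces, and they form an open cover of $N\setminus D$. For a piece $U$ put
\[
U'=\bigcup_{x\in U}B_{\tau(x)/5}(x).
\]
We call a set $Z\subset M$ \emph{tame} if, for every $z\in Z$, the image of $\pi_1(Z,z)$ in $\pi_1(M,z)$ is contained in a subgroup generated by at most $C$ elements.\\

\noindent\textit{Claim 1:} If $p\in D$ and $r\leq r_0$, every subset $Z$ of $M\cap B_{5r}(p)\cap\{\tau\geq r/4\}$ is tame.\\

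By Lemma \ref{lem:thick}(1) we may move the base point, along a fixed short path, to a point $z'$ where $\varrho>\delta_0\tau$. By Lemma \ref{lem:thick}(2), the loops under consideration are then homotopic to loops in
\[
Z_1=M\cap B_{6r}(p)\cap\{\varrho>\delta r/5\}.
\]
Put $t=c_1\delta r/50$. Choose a maximal subset of $Z_1$ which contains $z'$ and is $t$-separated for the intrinsic distance. By \eqref{eq:density} it has at most $C$ points. Join two of these points by the minimizing geodesic whenever their distance is at most $3t$. This gives a graph with at most $C$ edges. Intrinsic balls of radius $10t$ centred in $Z_1$ are convex, so every loop in $Z_1$ based at $z'$ is homotopic to an edge loop. The claim follows.\\

\noindent\textit{Claim 2:} For every piece $U$, the set $M\cap U'$ is tame.\\

For a bad cell this is a special case of Claim 1. Let $U$ be a neck with centre $p$, and fix one of its radii $r_*$. Put
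\[
\mathcal A=M\cap\{r_-/4<d_p<16r_+\}.
\]
This set contains $M\cap U'$ and is disjoint from $D$. Let $r$ be any radius of the neck. By \eqref{eq:tau} and Lemma \ref{lem:cone}(1), a point of $M$ with $\varrho>\delta\tau$ and $r/8\leq d_p\leq32r$ can be moved, along its integral curve, to any level of $d_p$ in $[r/32,128r]$. We refer to this operation as \emph{sliding}. It depends continuously on the point and on the level, and does not depend on $r$.

Let $z\in M\cap U'$, so that $\frac7{10}r_-<d_p(z)<4r_+$. We alternate two moves. The first is the move of Lemma \ref{lem:thick}(1), which changes $d_p$ by at most one percent. The second slides the point towards the level $r_*$, changing $d_p$ by a factor of two or stopping at that level. After finitely many steps we reach the level $r_*$. One more move of the first kind gives a point $z'$ with $\varrho(z')>\delta_0\tau(z')$ and $|d_p(z')-r_*|\leq r_*/100$. The path from $z$ to $z'$ lies in $\mathcal A$. It is therefore enough to consider loops in $\mathcal A$ based at $z'$.

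Such a loop is contained in $\{s\leq d_p\leq t\}$ for some $s$ and $t$ with
\[
r_-/4<s\leq r_*/2,\qquad4r_*\leq t<16r_+ .
\]
By Lemma \ref{lem:thick}(2), it is homotopic to a loop in $\{\frac9{10}s\leq d_p\leq\frac{11}{10}t\}$ on which $\varrho>\delta\tau$. Put
\[
s'=\min\{2s,r_*/2\},\qquad t'=\max\{t/2,4r_*\}.
\]
Slide the points with $d_p<s'$ to the level $s'$, and the points with $d_p>t'$ to the level $t'$. The first operation is allowed because the neck has a radius $r$ with $r/4\leq s\leq r$. The second is allowed because it has a radius $r$ with $4r\leq t\leq16r$. The base point does not move.

We have thus replaced $(s,t)$ by $(s',t')$. After finitely many repetitions, the loop lies in $M\cap\{r_*/2\leq d_p\leq4r_*\}$. This set is tame by \eqref{eq:tau} and Claim 1, which proves Claim 2.\\

\noindent\textit{Claim 3:} For every bad cell $V$ there is a set $P_V\subset M$ of at most $C$ points such that each $x\in M\cap V$ can be joined to $P_V$ in $M\cap B_{\tau(x)/5}(x)$.\\

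Let $V=U(p,r)$. Lemma \ref{lem:thick}(1) joins $x$ to a point of $M\cap B_{4r}(p)\cap\{\varrho>\delta_0r/2\}$. We take for $P_V$ a maximal subset of the latter set which is $(c_1\delta_0r/2)$-separated for the intrinsic distance. It has at most $C$ points by \eqref{eq:density}.\\

To conclude, fix a base point $o\in M\setminus D$. For a piece $U$, let $P^*_U$ be the set of those points of $U'$ which are equal to $o$ or belong to $P_V$ for a bad cell $V$ meeting $U$. By Lemma \ref{lem:count}, $\#P_U^*\leq C$.

We define a graph $\Gamma$, with a map to $M$, whose vertices are the points of the sets $P_U^*$. For each piece $U$ we add edges of two kinds:
\begin{itemize}
\item for each pair of points of $P_U^*$ that can be joined in $M\cap U'$, one such path;
\item at each point of $P_U^*$, the at most $C$ generators provided by Claim 2.
\end{itemize}
Then $\Gamma$ has at most $C(1+\ind(M))$ edges. Every path in $M\cap U'$ with endpoints in $P_U^*$ is homotopic to an edge path.

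Let $\gamma$ be a loop in $M$ based at $o$. Since $n\geq2$, we may assume that it avoids $D$. Subdivide it into arcs, each contained in a piece, so that consecutive arcs are assigned to different pieces. A subdivision point $x$ then lies in two distinct pieces $U$ and $V$. Necks are disjoint, so one of them, say $V$, is a bad cell. By Claim 3, the point $x$ is joined in $M\cap U'\cap V'$ to a point of $P_U^*\cap P_V^*$.

Inserting these paths, we write $\gamma$, up to homotopy, as a product of paths each of which lies in some $M\cap U'$ and has its endpoints in $P_U^*$. Hence $\pi_1(\Gamma,o)\to\pi_1(M,o)$ is surjective, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary B]
By \eqref{eq:lower}, each component of $M$ has area at least $c_2r_1^n$, so there are at most $C$ components. The assertion follows from Theorem A by abelianization.
\end{proof}

We turn to Theorem C, so from now on $n=7$. The additional fact we need is that, in a stable ball, the curvature concentrates at boundedly many points. Statements of this type are known (compare \cite{NV,Ede}). We include a proof, by the usual induction on the density, of the precise form we use. Let $\epsilon$, $r_0$ and $c_0$ be the constants of Lemma \ref{lem:cone}(2).

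\begin{lemm}\label{lem:points}
Let $n=7$. There are $m$ and $c>0$ with the following property. If $r\leq r_0$ and $M$ is stable in $B_{4Kr}(p)$, then there is a set $E$ of at most $m$ points such that
\[
\varrho\geq c\min\{r,d(\cdot,E)\}\qquad\text{on }B_r(p).
\]
\end{lemm}

\begin{proof}
Let $(\mathrm S_\theta)$ denote the same statement, with constants depending on $\theta$, under the additional assumption that $\Theta(x,Kr)\leq\theta$ for all $x\in B_{2r}(p)$. It is vacuous for $\theta<0$, and $(\mathrm S_\Lambda)$ is the lemma. It is thus enough to deduce $(\mathrm S_\theta)$ from $(\mathrm S_{\theta-\epsilon})$.

Let $s_0$ be the infimum of the radii $s\in(0,r]$ such that $\Theta(x,s)>\theta-\epsilon$ for some $x\in B_{2r}(p)$. If there are none, put $s_0=r$. For such a pair $(x,s)$ with $Ks\leq r$, Lemma \ref{lem:cone}(2) applies with centre $x$ at every radius between $Ks$ and $r$. Hence
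\begin{equation}\label{eq:outside}
\varrho\geq\tfrac13c_0\,d_x\qquad\text{on }B_r(p)\setminus B_{Ks}(x).
\end{equation}

If $s_0=0$, we let $s\to0$ and take for $E$ a limit of the corresponding points $x$.

If $0<s_0<r/2K$, we choose a pair $(x,s)$ with $s\leq2s_0$, include $x$ in $E$, and put $\Omega=B_r(p)\cap B_{Ks}(x)$. If $s_0\geq r/2K$, we put $\Omega=B_r(p)$. In both cases, by \eqref{eq:outside}, it only remains to treat $\Omega$, and there $\min\{r,d(\cdot,E)\}\leq2Ks_0$.

Cover $\Omega$ by at most $C$ balls of radius $r'=s_0/2K$ centred in $\Omega$. The concentric balls of radius $2r'$ lie in $B_{2r}(p)$. At their points we have $\Theta(\cdot,Kr')=\Theta(\cdot,s_0/2)\leq\theta-\epsilon$, by the definition of $s_0$. We apply $(\mathrm S_{\theta-\epsilon})$ to each of these balls and add the resulting points to $E$. Since $2Ks_0=4K^2r'$, this proves $(\mathrm S_\theta)$.
\end{proof}

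\begin{proof}[Proof of Theorem C]
We may assume that the index is finite. Write $b(X)$ for the sum of the Betti numbers of $X$ over $\F$.\\

\noindent\textit{Claim 1:} There is an admissible set $D$ with $\#D\leq C(1+\ind(M))$ such that $\varrho\geq c\,\tau$ on $N$, for a constant $c>0$.\\

Start from the set given by Lemma \ref{lem:adm}, and decompose its complement into cells. On a good cell of radius $r$, Lemma \ref{lem:cone}(2) gives $\varrho\geq c_0r\geq c_0\tau/3$. A bad cell of radius $r$ is covered by at most $C$ balls of radius $r/20K$ centred in it, and Lemma \ref{lem:points} applies to each of them. We add to the admissible set all the points obtained in this way. By Lemma \ref{lem:count} there are at most $C(1+\ind(M))$ of them. Since $\tau<3r$ on a cell of radius $r$, the claim follows.\\

In particular $\sing M\subset D$. We now decrease $\epsilon$ and $r_0$ so that Lemma \ref{lem:cone}(1) holds with $\delta=c/4$. In the closed case we add an $r_0$-dense set to $D$; Claim 1 remains valid. From here on, cells and necks refer to this set $D$.

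Call a neck \emph{long} if $r_+\geq32r_-$. For a long neck with centre $p$, Claim 1 and Lemma \ref{lem:cone}(1) show that $d_p$ is a proper submersion on $M\cap\{r_-<d_p<3r_+\}$. This set is therefore the product of an interval and a closed, possibly empty, manifold $S$. Define
\[
O=M\cap\{4r_-<d_p<r_+/2\},\qquad O_0=M\cap\{5r_-\leq d_p\leq r_+/4\}\setminus\{p\}.
\]
Taking unions over all long necks, put
\[
X=(M\setminus D)\setminus\bigcup O,\qquad X^+=(M\setminus D)\setminus\bigcup O_0 .
\]
Since necks are disjoint, $X^+$ is obtained from $X$ by attaching open collars. So the inclusion $X\subset X^+$ is a homotopy equivalence.\\

\noindent\textit{Claim 2:} $b(X)\leq C\,\#D$, and $b(S)\leq C$ for every long neck.\\

A cell of a long neck with $8r_-\leq r\leq r_+/8$ does not meet $X$. Hence $X$ is covered by the bad cells and by at most six cells from each neck. By Lemma \ref{lem:count}, these are at most $C\,\#D$ cells.

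For each such cell, of radius $r$, cover its intersection with $X$ by at most $C$ intrinsic balls of radius $c'r$ centred in that intersection. By Claim 1 and \eqref{eq:density}, this can be done with a fixed $c'>0$ so small that each ball is strongly convex and has radius at most $\tau/100$, where $\tau$ is evaluated at its centre.

Each of these balls meets at most $C$ others, and all their non-empty intersections are convex. Their union $\mathcal U$ is thus homotopy equivalent to the nerve of the cover, which has at most $C\,\#D$ simplices. Since $\tau\leq d_p$ for every $p\in D$, we have $X\subset\mathcal U\subset X^+$. The isomorphism $H_*(X)\to H_*(X^+)$ factors through $H_*(\mathcal U)$, so $b(X)\leq C\,\#D$.

For a radius $r$ of a long neck, the same argument applies to the inclusion of $M\cap\{d_p=2r\}$ in $M\cap\{r<d_p<3r\}$. It gives $b(S)\leq C$.\\

The open sets $X^+$ and $\bigcup O$ cover $M\setminus D$. Each $O$ is homotopy equivalent to the corresponding $S$, and $O\cap X^+$ to at most two copies of $S$. By the Mayer--Vietoris sequence and Claim 2, $b(M\setminus D)\leq C\,\#D$. Filling in a puncture changes $b$ by at most one. Therefore $b(M)\leq C(1+\ind(M))$.
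\end{proof}

\section{Complete hypersurfaces of Euclidean space}\label{sec:eucl}

The preceding sections were written so as to include the case $N=\R^{n+1}$, with $r_0=r_1=\infty$. There is one new feature: the neck centred at $p_1$ that contains all large spheres has $r_+=\infty$. This is the reason why, in the proof of Theorem A, loops are moved both outwards and inwards, towards a fixed radius $r_*$.

\begin{proof}[Proof of Theorem E]
By monotonicity, for all $p$ and $r$,
\[
\Theta(p,r)\leq\lim_{R\to\infty}R^{-n}|M\cap B_{R+|p|}(0)|\leq\Lambda .
\]
So \eqref{eq:density} holds. The proofs of Theorem A and Theorem C apply, with constants that depend only on $n$ and $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary F]
Let $M$ be the regular part of an area-minimizing boundary. Its singular set has dimension at most $n-7$ (see \cite[\S37]{Sim1}), it is stable, and it is connected by \cite{BG}. Comparison with spheres gives
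\[
|M\cap B_R(0)|\leq\tfrac12|\partial B_R(0)|.
\]
Hence Theorem E applies with index zero and with $\Lambda$ depending only on $n$. The regular part of a non-flat cone deformation retracts onto the regular part of its link. This gives the second assertion, the flat case being trivial.
\end{proof}

\end{document}
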